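\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheoremstyle{maintheorem}{3mm}{3mm}{\itshape}{}{\bfseries}{}{.5em}{#1 \thmnote{#3}.}
\theoremstyle{maintheorem}
\newtheorem*{mainthm}{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\tor}{\rho^{(2)}}
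\newcommand{\ct}{\chi^{(2)}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{The $L^2$-torsion polytope and amenable normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the $L^2$-torsion polytope to all $L^2$-acyclic groups of type $F$, without assuming the Atiyah Conjecture, and compute it whenever the group has a non-trivial amenable normal subgroup. It vanishes unless that subgroup is cyclic and central, in which case it is an explicit multiple of a segment. We also show that the $L^2$-torsion of a sofic group of type $F$ with an infinite amenable normal subgroup is zero. Both vanishing results extend to groups acting on acyclic complexes with amenable isotropy groups.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{$L^2$-torsion polytope} $P(G)$ of Friedl--Lück \cite{FL} is a formal difference of polytopes in $H_1(G;\R)$, taken up to translation. Its construction needs an $L^2$-acyclic group of type $F$ which satisfies the Atiyah Conjecture, because it passes through a determinant over the Linnell skew-field $\D(G)$.

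Friedl--Lück--Tillmann \cite{FLT} conjectured that $P(G)=0$ for amenable $G\neq\Z$. Funke \cite{Fu} showed that amenable groups satisfying the Atiyah Conjecture are of \emph{polytope class}: the polytope of a square matrix over $\Z G$ is a single polytope and not just a difference. He also proved $P(G)=0$ for groups of polytope class with a non-abelian elementary amenable normal subgroup. Kielak \cite{Ki} then established polytope class for all finitely generated torsion-free groups satisfying the Atiyah Conjecture, and settled the conjecture. He obtained $P(G)=0$ when such a group of type $F$ has a non-trivial amenable subnormal subgroup $N$, provided that $N$ is non-abelian or $G$ has trivial centre. Recent work of Jaikin-Zapirain--Kudlinska--Sánchez-Peralta \cite{JKS} and Chen \cite{Ch} attaches polytopes to the individual homology modules, again under the Atiyah Conjecture.

Our first theorem removes the Atiyah Conjecture from the construction, at the price of admitting convex bodies in place of polytopes. We write $H_1(G)_f$ for the first homology modulo torsion.

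\begin{mainthm}[\ref{thm:class} {\normalfont(Polytope class for all groups)}]
Let $G$ be a group with $H_1(G)_f$ finitely generated, and let $A\in M_n(\C G)$ be a weak isomorphism. Then the degree function $\phi\mapsto\deg_\phi A$ is the support function of a compact convex set $\PP(A)\subseteq H_1(G;\R)$.
\end{mainthm}

This yields an invariant $P(G)$ of every $L^2$-acyclic group of type $F$, which agrees with that of Friedl--Lück whenever the latter is defined (Proposition~\ref{prop:agree}). Our main result determines it in the presence of amenability. A complex is called \emph{acyclic} if it has the integral homology of a point; it need not be cocompact or finite-dimensional.

\begin{mainthm}[\ref{thm:vanishing} {\normalfont(Vanishing $L^2$-torsion polytope)}]
Let $G$ be any group of type $F$.
\begin{enumerate}
\item If there is an acyclic $G$-CW-complex whose isotropy groups are amenable and not cyclic, then $P(G)=0$. This applies if $G$ has a non-cyclic amenable subgroup which is normal or commensurated.
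\item If $N=\langle z\rangle$ is an infinite cyclic normal subgroup and $\bar z\in H_1(G)_f$ is the class of $z$, then $P(G)=-\ct(G/N)\cdot[0,\bar z]$. This is to be read as $0$ if $\bar z=0$, which is the case if $z$ is not central.
\end{enumerate}
\end{mainthm}

The normal closure of an amenable subnormal subgroup is amenable. So this contains the vanishing theorems of Funke and Kielak, and it decides exactly when a group of type $F$ with a non-trivial amenable normal subgroup has $P(G)=0$.

The polytope is modelled on the $L^2$-torsion $\tor(G)$. For groups satisfying the Determinant Conjecture, Wegner \cite{We} proved $\tor(G)=0$ if $G$ has an infinite \emph{elementary} amenable normal subgroup. Li--Thom \cite{LT} proved it if $G$ itself is infinite amenable. The case of an arbitrary infinite amenable normal subgroup is recorded as open by Kirstein--Kremer--Lück \cite[Section 9.1]{KKL}. We settle it for sofic groups.

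\begin{mainthm}[\ref{thm:torsion} {\normalfont(Vanishing $L^2$-torsion)}]
Let $G$ be a sofic group of type $F$. If there is an acyclic $G$-CW-complex whose isotropy groups are infinite and amenable, then $\tor(G)=0$. This applies if $G$ has an infinite amenable subgroup which is normal or commensurated.
\end{mainthm}

We have not been able to weaken soficity to the Determinant Conjecture for $G$; see Remark~\ref{rem:open}.

Several ideas come from earlier work. Contracting a chain complex with harmless denominators is the strategy of Rosset \cite{Ro} and Wegner \cite{We}, brought to polytopes in \cite{Fu,Ki}. Without a skew-field we only find approximate contractions, and we repair them using free projections. Convexity of twisted determinants goes back to Liu \cite{Liu}. Collapsing F{\o}lner tiles is familiar from the study of torsion homology growth \cite{KKN,ABFG}, and the link between determinants and entropy is due to Li--Thom \cite{LT} and, for sofic groups, to Hayes \cite{Ha}.

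\section{Background on $L^2$-invariants and rational closures}

Groups are countable and modules are left modules unless stated otherwise. Matrices act on row vectors from the right, so in a product $ab$ the map $a$ is applied first. We write $d$ for the total differential of a chain complex and $[d,\gamma]=d\gamma+\gamma d$.

\subsection{$L^2$-invariants}
Let $\M$ be a von Neumann algebra with a faithful normal tracial state, and let $\Tr$ be the induced unnormalized trace on matrices. The algebra $\U(\M)$ of affiliated operators is von Neumann regular. Its modules have a dimension which is additive, continuous under directed unions of submodules, and preserved by induction along trace-preserving inclusions \cite[Chapters 6 and 8]{Lu}. The rank $\rk A$ of a matrix is the dimension of its row module. A square matrix over $\M$ is a \emph{weak isomorphism} if it is invertible over $\U(\M)$. For the group von Neumann algebra $\mathcal N(G)$ we write $\U(G)$, and $b^{(2)}_j(C;L)=\dim H_j(\U(L)\otimes_{\Z L}C)$ for a $\Z G$-chain complex $C$ and $L\le G$.

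If $\mu$ is the spectral measure of $AA^*$, put $\log\det'A=\frac12\int_{(0,\infty)}\log\lambda\,d\mu(\lambda)$. The $L^2$-torsion of a finite based free $L^2$-acyclic complex is $\tor(C)=-\sum_j(-1)^j\log\det'd_j$. Sofic groups satisfy the Determinant Conjecture, that is, $\log\det'A\ge0$ for all matrices over $\Z G$ \cite{ES}. In particular these numbers are finite.

\begin{lem}\label{lem:CG}
If there is an acyclic $L$-CW-complex with infinite amenable isotropy groups, then the group $L$ is $L^2$-acyclic.
\end{lem}
\begin{proof}
The equivariant homology spectral sequence converges to $H_*(L;\U(L))$. Its first page consists of sums of modules $H_q(L_\sigma;\U(L))$. These have dimension zero because infinite amenable groups are $L^2$-acyclic \cite{CG}, \cite[Theorem 7.2]{Lu}.
\end{proof}

If $N\le G$, the tuples of elements of $G/N$ form the simplices of a contractible $G$-CW-complex. Its isotropy groups are the finite intersections of conjugates of $N$. If $N$ is normal or commensurated, they are commensurable with $N$. This accounts for the special cases in our theorems, since a torsion-free virtually cyclic group is cyclic.

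\subsection{Enlargements}
Suppose that $H=H_1(G)_f$ is finitely generated. An \emph{enlargement} is a tracial von Neumann algebra $\M\supseteq\mathcal N(G)$ with a continuous trace-preserving action of the torus $\operatorname{Hom}(H,S^1)$ which extends the trace of $\mathcal N(G)$ and the action $\chi\cdot g=\chi(g)g$. Put $\U=\U(\M)$. The algebraic sum $\A=\bigoplus_{h\in H}\M_h$ of the eigenspaces is an $H$-graded $*$-algebra containing $\C G$.

Let $\phi\colon H\to\Z$ be \emph{primitive}, i.e.\ surjective. We also view $\phi$ as a map on $G$, and pick $t\in G$ with $\phi(t)=1$. Let $\M_\phi$ be the fixed algebra of the circle $\{z^\phi\mid z\in S^1\}$ and $\U_\phi=\U(\M_\phi)$. The element $t$ normalizes $\U_\phi$, and the circle action shows that its powers are independent over $\U_\phi$. Thus we have a skew Laurent polynomial ring
\[\A\subseteq\U_\phi[t^{\pm}]\subseteq\U .\]
For a free $\Z G$-chain complex $C$ we have $\U_\phi[t^\pm]\otimes_{\Z G}C=\U_\phi\otimes_{\Z[\ker\phi]}C$. The homology of this complex therefore has $\U_\phi$-dimension $b_j^{(2)}(C;\ker\phi)$.

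\subsection{Rational closure and torsion}
A \emph{presentation} of a matrix $u$ over $\U$ is an expression $u=a\sigma^{-1}b$ with $a,b,\sigma$ over $\A$ and $\sigma$ a weak isomorphism. We call $\sigma$ the \emph{denominator}. Sums and products of matrices with denominators $\sigma,\sigma'$ have presentations with the denominators
\begin{equation}\label{eq:blocks}
\begin{pmatrix}\sigma&0\\0&\sigma'\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}\sigma&-ba'\\0&\sigma'\end{pmatrix}.
\end{equation}
So the elements with a presentation form a ring $\Lambda$, the \emph{rational closure} of $\A$. If $u=a\sigma^{-1}b$ is invertible over $\U$, then $u^{-1}$ is the lower right block of $\hat u^{-1}$, where
\begin{equation}\label{eq:cramer}
\hat u=\begin{pmatrix}\sigma&b\\-a&0\end{pmatrix},\qquad [u]=[\hat u]-[\sigma]\in K_1(\Lambda).
\end{equation}

Let $C$ be a finite based free $L^2$-acyclic $\Z G$-chain complex. Its Laplacians are weak isomorphisms, so $\Lambda\otimes C$ has a chain contraction $\Gamma$. The Reidemeister torsion
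\[\tau(C)=[(d+\Gamma)_{\rm odd}]=-[(d+\Gamma)_{\rm ev}]\in K_1(\Lambda)/\{\pm1\}\]
does not depend on $\Gamma$ and is additive in based short exact sequences.

\section{Polytope class without the Atiyah Conjecture}

In this section we replace the Dieudonné determinant by an index and prove the following.

\begin{thm}[Polytope class for all groups]\label{thm:class}
Let $A\in M_n(\A)$ be a weak isomorphism. There is a non-empty compact convex set $\PP(A)\subseteq H\otimes\R$ such that $\deg_\phi A=\max_{\PP(A)}\phi$ for all primitive $\phi$.
\end{thm}

We first define the degree. Fix a primitive $\phi$, put $\Pi=\U_\phi[t]$, and take dimensions over $\U_\phi$. Let $\F_\phi$ be the set of $u\in\U$ with $\dim(\Pi+\Pi u)/\Pi<\infty$. This is a ring, since $(\Pi v+\Pi uv)/\Pi v$ is a quotient of $(\Pi+\Pi u)/\Pi$. It contains $\U_\phi[t^\pm]$.

\begin{dfn}[Degree and width]
For $u\in GL_n(\F_\phi)$ choose a submodule $Y$ of finite codimension in both $\Pi^n$ and $\Pi^nu$, and put
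\[\deg_\phi u=\dim\Pi^n/Y-\dim\Pi^nu/Y.\]
The \emph{width} is $w_\phi(u)=\deg_\phi u+\deg_{-\phi}u$ whenever both terms are defined.
\end{dfn}

Additivity of the dimension shows that $\deg_\phi$ is independent of $Y$ and is a homomorphism $K_1(\F_\phi)\to\R$. It satisfies $\deg_\phi(\pm g)=\phi(g)$ for $g\in G$.

\begin{lem}[Toeplitz formula]\label{lem:toeplitz}
Let $A\in M_n(\U_\phi[t^\pm])$ be invertible over $\U$. Write $A=\sum_{i\le m}A_i$ with $A_i$ homogeneous of degree $i$, and let $c_k$ be the nullity over $\U$ of the block matrix $(A_{m-i+j})_{0\le i,j<k}$. Then $A\in GL_n(\F_{\pm\phi})$ and
\[\deg_\phi A=nm-\lim_{k\to\infty}c_k,\qquad w_\phi(A)=\dim\U_\phi[t^\pm]^n/\U_\phi[t^\pm]^nA.\]
\end{lem}
\begin{proof}
Multiplying by a power of $t$, we may assume that $A_i=0$ for $i<0$. Let $V$ consist of the $v\in\Pi^n$ for which $vA$ lives in degrees $<m$. Multiply the $i$th block row by $t^i$ on the left and the $j$th block column by $t^{-m-j}$ on the right. This gives a matrix over $\U_\phi$ whose kernel is the part of $V$ living in degrees $<k$. Hence $c_k$ increases to $c=\dim V$, and $c\le nm$ because $A$ is injective.

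For $L\ge m$, the vectors $v\in\Pi^n$ such that $vA$ lives in degrees $<L$ form the direct sum of $t^{L-m}V$ and the polynomials of degree $<L-m$. So the polynomials of degree $<L$ have an image of dimension $nL-n(L-m)-c$ in $\Pi^n/\Pi^nA$. Therefore $\dim\Pi^n/\Pi^nA=nm-c$. This shows that $A^{-1}$ has entries in $\F_\phi$ and proves the first formula.

Let $c'$ be the dimension of the module of vectors $v$ living in negative degrees for which $vA$ lives in non-negative degrees. The first formula for $-\phi$ reads $\deg_{-\phi}A=-c'$. For a Laurent vector $v$, the condition that $vA$ lives in degrees $[0,L)$ splits into separate conditions on the negative and non-negative parts of $v$. These vectors thus form a module of dimension $n(L-m)+c+c'$. So every window of $L\ge m$ consecutive degrees has an image of dimension $nm-c-c'$ in the cokernel, which gives the second formula.
\end{proof}

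Hence $\Lambda\subseteq\F_\phi$, and every $\deg_\phi$ is defined on $K_1(\Lambda)$. By the lemma and \eqref{eq:cramer}, it does not change when $\M$ is enlarged further. We next express the numbers $c_k$ analytically.

\begin{lem}\label{lem:asymptotic}
Let $B(\lambda)=\sum_{i\ge0}\lambda^iB_i$ be a polynomial in a central variable with coefficients in $M_n(\M)$. Let $c_k$ be the nullity of $(B_{i-j})_{0\le i,j<k}$. Then
\[\lim_{\lambda\downarrow0}\frac{\Tr\log(B(\lambda)B(\lambda)^*+\lambda^{2k})}{2\log\lambda}=c_k.\]
\end{lem}
\begin{proof}
Consider $n\times2n$ matrices $Y$ over $\M[\lambda]$ such that $YZ=\lambda^k$ for some $Z$ over $\M[\lambda]$. Let $\ell(Y)$ be the dimension of the cokernel of $Y$ on columns over $\U[\lambda]$, as a right $\U$-module. Put $q_Y(\lambda)=\Tr\log(YY^*)/(2\log\lambda)$. For $Y_0=(B,\lambda^k)$ we have $\ell(Y_0)=c_k$, and we must show that $q_{Y_0}\to\ell(Y_0)$.

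Let $p$ be the largest projection with $pY(0)=0$. The cokernel of $Y$ is killed by $\lambda^k$ and has dimension $\Tr p$ modulo $\lambda$. Thus $0\le\ell(Y)\le k\Tr p$. Moreover $YY^*$ is bounded below by a constant times $\lambda^{2k}$ for small $\lambda>0$, and it converges in norm to an operator with kernel projection $p$. So all limit points of $q_Y$ also lie in $[0,k\Tr p]$.

Now factor $Y=EY'$ with $E=1-p+\lambda p$. The matrix $Y'$ is polynomial and satisfies $Y'(ZE)=\lambda^k$. By additivity of the dimension and multiplicativity of the Fuglede--Kadison determinant,
\[\ell(Y)=\Tr p+\ell(Y'),\qquad q_Y=\Tr p+q_{Y'}.\]
Iterating from $Y_0$ gives matrices $Y_i$ and projections $p_i$ with $\sum_i\Tr p_i\le c_k$. The limit points of $q_{Y_0}-\ell(Y_0)=q_{Y_i}-\ell(Y_i)$ have absolute value at most $k\Tr p_i$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
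Write $A=\sum_{h\in H}A_h$, and put $A_x=\sum_he^{x(h)}A_h$ for $x\in\operatorname{Hom}(H,\C)$. We claim that
\[f(x,y)=\tfrac12\Tr\log(A_xA_x^*+e^{2y})\]
is convex on $\operatorname{Hom}(H,\R)\times\R$. Take a real line $(x+s\xi,y+s\eta)$ and allow $s$ to be complex. The matrix $Y(s)=(A_{x+s\xi},e^{y+s\eta})$ is holomorphic, and $S=YY^*$ is invertible. With $Y'=\partial_sY$ we have
\[\partial_s\partial_{\bar s}\Tr\log S=\Tr\big(S^{-1}Y'(1-Y^*S^{-1}Y)Y'^*\big)\ge0,\]
because $Y^*S^{-1}Y$ is a projection. The imaginary part of $s$ acts on $S$ by trace-preserving automorphisms. So the subharmonic function $\Tr\log S$ depends only on $\operatorname{Re}s$, and the claim follows.

For $\psi\in\operatorname{Hom}(H,\Z)$ put
\[h(\psi)=\lim_{k\to\infty}\lim_{T\to\infty}f(T\psi,-kT)/T.\]
The inner limit exists by convexity and is non-increasing in the real parameter $k$. We have $h(0)=0$ because $AA^*$ has no kernel. If $\phi$ is primitive, then in the notation of Lemma~\ref{lem:toeplitz} we have $A_{T\phi}=e^{mT}B(e^{-T})$ with $B_i=A_{m-i}$. For large integers $k$, Lemma~\ref{lem:asymptotic} shows that the inner limit is $nm-c_{k+m}$. Thus $h(\phi)=\deg_\phi A$.

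Clearly $h(a\psi)=ah(\psi)$ for integers $a>0$, so $h$ is finite. The inequality
\[f(T(\phi+\psi),-2kT)\le\tfrac12f(2T\phi,-2kT)+\tfrac12f(2T\psi,-2kT)\]
shows that $h$ is subadditive. So $h$ extends to a sublinear function on $\operatorname{Hom}(H,\R)$, and every such function is the support function of a compact convex set.
\end{proof}

By \eqref{eq:cramer}, $\PP$ extends to a homomorphism from $K_1(\Lambda)$ to the Grothendieck group of compact convex sets in $H\otimes\R$ under Minkowski sum. Modulo translations, this group consists of the differences of sublinear functions modulo linear functions. It contains the integral polytope group $\mathcal P_T(H)$ of \cite{FL,Fu}.

\begin{dfn}[$L^2$-torsion polytope]
For a finite free $L^2$-acyclic $G$-CW-complex $X$ we put $P(X;G)=-\PP(\tau(C_*(X)))$, modulo translations. If $G$ is $L^2$-acyclic and of type $F$, we put $P(G)=P(EG;G)$.
\end{dfn}

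We keep the customary name, although we do not claim that $\PP(A)$ is always a polytope.

\begin{prop}\label{prop:agree}
$P(X;G)$ is a $G$-homotopy invariant. If $G$ is torsion-free and satisfies the Atiyah Conjecture, it is the $L^2$-torsion polytope of Friedl--Lück.
\end{prop}
\begin{proof}
A change of cellular basis only causes a translation. A $G$-homotopy equivalence changes $\tau$ by the class of some $A\in GL_n(\Z G)$. Since $\PP(A)+\PP(A^{-1})=\{0\}$, the set $\PP(A)$ is a point.

For the second claim we use the description in \cite[Section 2]{Fu}. Let $K=\ker(G\to H)$. The skew-field $\D(G)\subseteq\Lambda$ is the Ore localization of $\D(K)*H$, so $K_1(\D(G))$ is generated by the non-zero $x\in\D(K)*H$. The Friedl--Lück polytope is the image of $-\tau(\D(G)\otimes C_*(X))$ under the homomorphism sending such an $x$ to the convex hull of its support in $H$. The top $\phi$-homogeneous part of $x$ is invertible. So all $c_k$ vanish in Lemma~\ref{lem:toeplitz}, and $\deg_\phi x$ is the maximum of $\phi$ on the support. The two homomorphisms therefore agree.
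\end{proof}

The relation of \cite{FL} between widths and Euler characteristics also persists.

\begin{lem}\label{lem:euler}
If $C$ is finite, based free and $L^2$-acyclic and $\phi$ is primitive, then the numbers $b^{(2)}_j(C;\ker\phi)$ are finite and $w_\phi(\tau(C))=\sum_j(-1)^jb^{(2)}_j(C;\ker\phi)$.
\end{lem}
\begin{proof}
Let $C$ live in degrees $a,\dots,b$. For $b\le a+1$ this is Lemma~\ref{lem:toeplitz}. Otherwise let $E$ be the complex given by the weak isomorphism $d_{a+1}^*d_{a+1}$ in degrees $a+1$ and $a$. The pair $(d_{a+1}^*,1)$ is a chain map $E\to C$. Cancelling the identity block in its mapping cone leaves a complex in degrees $a+1,\dots,b$ with the same homology and torsion. Both sides of the formula are additive, so we conclude by induction.
\end{proof}

\section{Amenability and the $L^2$-torsion polytope}

\begin{thm}[Vanishing $L^2$-torsion polytope]\label{thm:vanishing}
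Let $G$ be a group of type $F$.
\begin{enumerate}
\item If there is an acyclic $G$-CW-complex with non-cyclic amenable isotropy groups, then $G$ is $L^2$-acyclic and $P(G)=0$.
\item If $N=\langle z\rangle$ is an infinite cyclic normal subgroup, then $G$ is $L^2$-acyclic and $P(G)=-\ct(G/N)\cdot[0,\bar z]$, read as $0$ if $\bar z=0$.
\end{enumerate}
\end{thm}

The idea is to show that $P(G)$ is flat in every direction $\phi$ with $L^2$-acyclic kernel. Under the Atiyah Conjecture one can contract the chain complex over $\D(\ker\phi)[t^\pm]$. In general we can do this only up to an error of small rank, whose degree in $t$ we cannot control. We shall trade this error for a denominator of small width.

Fix a primitive $\phi$. Let $\Lambda_0\subseteq\U_\phi$ be the rational closure of $\A\cap\M_\phi$, and put $\LL=\Lambda_0[t^\pm]$. These rings grow when we enlarge $\M$, which we shall do finitely many times.

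\begin{lem}[General position]\label{lem:free}
Let $D\in M_n(\U)$. After enlarging $\M$, there is a torus-invariant projection $p\in M_n(\M)$ with $\Tr p=\rk D$ such that $\sigma=pDp+1-p$ is invertible over $\U$ and $g=p\sigma^{-1}p$ satisfies $DgD=D$. If $D$ has entries in $\Lambda_0$, so does $g$.
\end{lem}
\begin{proof}
Form the tracial free product $M_n(\M)*L^\infty[0,1]$, with the torus acting trivially on the second factor. It equals $M_n(\M')$, where $\M'\supseteq\M$ is the commutant of the scalar matrices. Take a projection $p\in L^\infty[0,1]$ with $\Tr p=\rk D$.

Free projections $p,q$ satisfy $\Tr(p\wedge q)=\max(0,\Tr p+\Tr q-n)$, see \cite[Example 3.6.7]{VDN}. Let $l$ and $r$ be the left and right supports of $D$. They are free from $p$ and have the same trace as $p$. So $pl$ has left and right supports $p$ and $l$, and $rp$ has left and right supports $r$ and $p$. Hence $pDp$ has both supports equal to $p$, and $\sigma$ is invertible. We get $pl(DgD-D)=pDgD-pD=0$, and therefore $DgD=D$. The last claim holds because $\Lambda_0$ is closed under inverting matrices, as in \eqref{eq:cramer}.
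\end{proof}

We apply this to rectangular matrices by padding them with zeros.

\begin{lem}[Approximate contractions]\label{lem:approx}
Let $C$ be a finite based free $\Z G$-chain complex with $b^{(2)}_j(C;\ker\phi)=0$ for all $j$, and let $\delta>0$. After enlarging $\M$, there is a map $\gamma$ of degree one over $\LL$ such that each component of $e=1-[d,\gamma]$ factors as $e_j=Q_jY_j$, with $Q_j$ over $\Lambda_0$, $Y_j$ over $\Z G$ and $\rk Q_j\le\delta$.
\end{lem}
\begin{proof}
Let $E_L$ denote a column of the blocks $t^i\cdot1$ with $|i|\le L$. For large $L$, a matrix $y$ over $\LL$ can be written uniquely as $y=y^\flat E_L$ with $y^\flat$ over $\Lambda_0$. The number $r(y)=\rk y^\flat$ is the dimension of the $\U_\phi$-module spanned by the rows of $y$. It suffices to make every $r(e_j)$ small. If the degrees occurring in $d$ lie in $[-m,m]$, then $r(d_jy)\le(2m+1)r(y)$.

We construct $\gamma_j$ inductively, starting from zero below the lowest degree of $C$. Put $y=1-d_j\gamma_{j-1}$, so that $yd_j=d_je_{j-1}$. Let $W$ be the $\U_\phi$-span of the rows of $y$. The cycles in $W$ have codimension at most $(2m+1)r(e_{j-1})$. The boundaries form the increasing union of the $\U_\phi$-spans $B_L$ of the rows of $E_Ld_{j+1}$, and the homology has dimension zero. So for any $\delta'>0$ and large $L$,
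\[\dim W/(W\cap B_L)\le(2m+1)r(e_{j-1})+\delta'.\]
Write $y=y^\flat E_{L'}$ and $E_Ld_{j+1}=DE_{L'}$ with $L'$ large. Lemma~\ref{lem:free} gives $g$ over $\Lambda_0$ with $DgD=D$. Put $\gamma_j=y^\flat gE_L$. Then $e_j=y^\flat(1-gD)E_{L'}$. As $1-gD$ kills the rows of $D$, we get $r(e_j)\le(2m+1)r(e_{j-1})+\delta'$. Since $C$ is finite, a sufficiently small $\delta'$ gives the claim.
\end{proof}

\begin{prop}[Flatness]\label{prop:flat}
Let $C$ be a finite based free $L^2$-acyclic $\Z G$-chain complex, and let $h$ be the support function of $\PP(\tau(C))$. If $b^{(2)}_j(C;\ker\phi)=0$ for all $j$, then
\[h(\psi+s\phi)=h(\psi)+s\,h(\phi)\qquad\text{for all }\psi\in H^1(G;\R),\ s\in\R.\]
\end{prop}
\begin{proof}
Say that a matrix has \emph{cost at most $\eta$} if it has a presentation whose denominator satisfies $w_\phi\le\eta$. By \eqref{eq:blocks}, costs are subadditive under sums and products, and matrices over $\LL$ have cost zero. Let $J$ be the number of degrees in which $C$ lives, and let the powers of $t$ in $d$ lie in $[-m,m]$. Fix $\delta>0$ and take $\gamma$, $e$, $Q_j$, $Y_j$ from Lemma~\ref{lem:approx}.

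\smallskip
\emph{Step 1:} There are $g_j$ of cost at most $2m\delta$ with $D_jg_jD_j=D_j$ for $D_j=d_{j+1}Q_j$.

The matrix $D_j$ has rank at most $\delta$, and its degrees lie in $[-m,m]$. Take $p$, $\sigma$, $g_j$ from Lemma~\ref{lem:free}. The cokernel of $\sigma$ over $\U_\phi[t^\pm]$ is the cokernel of $pD_jp$ on $\bigoplus_it^i\U_\phi^np$. Each summand has dimension $\Tr p\le\delta$. The map is injective and moves degrees by at most $m$, so every window of degrees has an image of dimension at most $2m\delta$ in the cokernel. By Lemma~\ref{lem:toeplitz}, $w_\phi(\sigma)\le2m\delta$. As $\sigma$ has cost zero, \eqref{eq:cramer} shows that $\sigma^{-1}$ has cost at most $2m\delta$. The same then holds for $g_j$.

\smallskip
\emph{Step 2:} $C$ has a chain contraction over $\Lambda$ of cost at most $3\eta$, where $\eta=2mJ\delta$.

Put $\gamma'_j=Q_jg_j$, so that $\gamma'$ has degree one and cost at most $\eta$. We have $d\gamma'de=de$, since $D_jg_jD_jY_j=D_jY_j$. Consider the chain map
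\[e'=(1-[d,\gamma'])e=1-[d,\gamma+\gamma'e].\]
It satisfies $de'=de-d\gamma'de=0$, and hence also $e'd=0$. Since $C$ is $L^2$-acyclic, $1=[d,\kappa]$ for some $\kappa$ over $\U$. Therefore $e'^2=e'[d,\kappa]e'=0$. So $\Gamma=(\gamma+\gamma'e)(1+e')$ satisfies $[d,\Gamma]=(1-e')(1+e')=1$. Its two factors have cost at most $\eta$ and $2\eta$.

\smallskip
\emph{Step 3:} Conclusion.

The matrices $u=(d+\Gamma)_{\rm odd}$ and $u'=(d+\Gamma)_{\rm ev}$ have denominators $\sigma,\sigma'$ of width at most $3\eta$. By \eqref{eq:cramer},
\[\tau(C)=[\hat u]-[\sigma]=[\sigma']-[\hat u'].\]
Widths of matrices over $\A$ are non-negative, so $w_\phi(\hat u)\le6\eta$. By Theorem~\ref{thm:class}, $h$ is thus the difference of the support functions of two convex sets of $\phi$-width at most $6\eta$ and $3\eta$. Any sublinear function $h'$ satisfies
\[-h'(\phi)-h'(-\phi)\le h'(\psi+\phi)-h'(\psi)-h'(\phi)\le0.\]
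Hence $|h(\psi+\phi)-h(\psi)-h(\phi)|\le9\eta$. The function $h$ does not depend on the enlargement, so we may let $\delta\to0$. This proves the case $s=1$. The case $s>0$ follows by homogeneity, and the case $s<0$ by applying it to $\psi+s\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
The group $G$ is torsion-free, so it is $L^2$-acyclic by Lemma~\ref{lem:CG}. Let $h$ be the support function of $\PP(\tau(C_*(EG)))$.

(1) Let $\phi$ be primitive. A non-cyclic subgroup does not embed in $\Z$, so it meets $\ker\phi$ in a non-trivial, hence infinite, subgroup. By Lemma~\ref{lem:CG}, $\ker\phi$ is $L^2$-acyclic. Proposition~\ref{prop:flat}, applied to a basis of $H^1(G;\Z)$, shows that $h$ is linear. This means $P(G)=0$.

(2) If $\phi$ is primitive with $\phi(z)=0$, then $\ker\phi$ contains $N$ and is $L^2$-acyclic. If $\bar z=0$, we conclude as before. Otherwise these $\phi$ span the hyperplane annihilating $\bar z$. By Proposition~\ref{prop:flat} and homogeneity, $h(\psi)$ equals $c\cdot\max(0,\psi(z))$ plus a linear function, for some $c\in\R$. That is, $P(G)=-c\cdot[0,\bar z]$.

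To find $c$, take a primitive $\phi$ with $\phi(z)\ne0$. Then $\ker\phi$ embeds in $G/N$ with index $|\phi(z)|$. Lemma~\ref{lem:euler} gives
\[c\,|\phi(z)|=\ct(\ker\phi)=|\phi(z)|\cdot\ct(G/N).\qedhere\]
\end{proof}

\section{Amenability and the $L^2$-torsion}

\begin{thm}[Vanishing $L^2$-torsion]\label{thm:torsion}
Let $G$ be a sofic group of type $F$. If there is an acyclic $G$-CW-complex with infinite amenable isotropy groups, then $\tor(G)=0$.
\end{thm}

We again look for contractions up to a small error, but now the error is measured by entropy. We then recover the determinants by counting integral cycles. This section is independent of the previous two.

\subsection{Thin complexes}
Fix a sofic approximation of $G$: finite sets $V_k$ with permutations $v\mapsto vg$ which are asymptotically multiplicative and asymptotically free. Fix also a non-principal ultrafilter $\omega$.

Consider sequences $a=(a_k)$ of integer $V_k\times V_k$ matrices whose rows and columns have uniformly bounded $\ell^1$-norm, and let $\|a\|$ be the least bound. Then $\|za_k\|_p\le\|a\|\|z\|_p$ for $p=1,2$. The sequences with $o(|V_k|)$ non-zero entries form an ideal. Let $\RR$ be the quotient ring. The permutation matrices give a ring homomorphism $\Z G\to\RR$.

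For a finite matrix $a$ over $\RR$ and $R>0$ put
\[\ent_R(a)=\lim_\omega\frac1{|V_k|}\log\#\{za_k\mid z\text{ integral},\ \|z\|_1\le R|V_k|\}.\]
In dimension at most $\delta|V_k|$, the number of integer vectors with $\|z\|_1\le R|V_k|$ is at most
\begin{equation}\label{eq:count}
\exp(\beta(\delta,R)|V_k|),\qquad\beta(\delta,R)=\delta\log(6+6R/\delta).
\end{equation}
Note that $\beta(\delta,R)\to0$ as $\delta\to0$. Directly from the definition,
\begin{equation}\label{eq:ent}
\ent_R(a+b)\le\ent_R(a)+\ent_R(b),\qquad\ent_R(abc)\le\ent_{R\|a\|}(b).
\end{equation}
Together these show that $\ent_R$ does not depend on representatives.

\begin{dfn}[Thin complexes]
Let $F$ be a based free $\Z G$-chain complex, bounded below and of any rank. By a subcomplex we mean one spanned by basis elements. We call $F$ \emph{thin} if for every finite subcomplex $F_0$ and all $R,\eps>0$ there is an $\RR$-linear map $\gamma\colon\RR\otimes F_0\to\RR\otimes F$ of degree one with $\ent_R(1-[d,\gamma])\le\eps$. Here $1$ denotes the inclusion.
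\end{dfn}

\begin{lem}\label{lem:closure}
Thinness is invariant under shifts and chain homotopy equivalence. If a subcomplex $F'\subseteq F$ and the quotient $F''=F/F'$ are thin, so is $F$. Directed unions of thin subcomplexes, and direct sums of thin complexes, are thin.
\end{lem}
\begin{proof}
Let $f\colon F\to F'$ and $g\colon F'\to F$ be chain maps with $fg=1-[d,\kappa]$. For $\gamma=\kappa+f\gamma'g$ we have $1-[d,\gamma]=f(1-[d,\gamma'])g$. So homotopy invariance follows from \eqref{eq:ent}.

For extensions, let $\pi',\pi''$ be the coordinate projections of $F=F'\oplus F''$. Given $F_0$, $R$ and $\eps$, choose $\gamma''$ on the image of $F_0$ in $F''$ such that $e''=1-[d,\gamma'']$ has $\ent_R(e'')\le\eps$. Put $\gamma_1=\pi''\gamma''$ and $e_1=1-[d,\gamma_1]$. Then $e_1\pi''=\pi''e''$.

Let $F_1$ be a finite subcomplex carrying the image of $e_1$. Choose $\gamma'$ on $F_1\cap F'$ such that $e'=1-[d,\gamma']$ has $\ent_{R\|e_1\|}(e')\le\eps$. On $F_1$ put $\gamma_2=\pi'\gamma'$ and $e_2=1-[d,\gamma_2]$. Then $\pi'e_2=\pi'e'$, and
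\[1-[d,\gamma_1+e_1\gamma_2]=e_1e_2=e_1\pi'e'+\pi''e''e_2.\]
By \eqref{eq:ent} this map has $\ent_R\le2\eps$. Shifts and directed unions are clear, and direct sums follow.
\end{proof}

\begin{lem}\label{lem:amenable}
Let $N\le G$ be infinite and amenable, and let $P$ be a free $\Z N$-resolution of $\Z$. Then $F=\Z G\otimes_{\Z N}P$ is thin.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:closure} we may take the homogeneous standard resolution, with basis elements $[a_1,\dots,a_j]=(1,a_1,\dots,a_j)$ for $a_i\in N$. Fix $F_0$, $R$ and $\delta\in(0,1)$. Let $\Omega\subseteq N$ be the finite set of all $a_i$ occurring in the basis of $F_0$. At level $k$, the coordinates of $\RR\otimes F_0$ are the \emph{cells} $(v,[a_1,\dots,a_j])$ with $v\in V_k$. The \emph{vertices} of such a cell are $v,va_1,\dots,va_j$.

Choose a finite $T\subseteq N$ with $|aT\triangle T|\le\delta|T|$ for $a\in\Omega$ and $(1-\delta)^{|T|}\le\delta$. Call $v$ \emph{good} if the sofic approximation is multiplicative and free at $v$ on all words of length at most $10$ in $(\Omega\cup T)^{\pm1}$. All but $o(|V_k|)$ points are good.

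Give the points of $V_k$ independent uniform labels in $[0,1]$. Let $c(v)=v\theta(v)$, with $\theta(v)\in T$, be the point of $vT$ with the least label. If $v$ is good and $a\in\Omega$, then $c(va)\ne c(v)$ has probability at most $\delta$. The label of $c(v)$ exceeds $\delta$ with probability at most $\delta$. So the expected number of values of $c$ is at most $(2\delta+o(1))|V_k|$.

Call a cell \emph{regular} if its vertices are good and $c$ is constant on them. For large $k$ we can fix the labels so that the number of values of $c$ plus the number of irregular cells is at most $C\delta|V_k|$, where $C$ depends only on $F_0$.

Let $\gamma_k$ cone off cells: for $\theta=\theta(v)$ it sends
\[(v,[a_1,\dots,a_j])\longmapsto(v\theta,[\theta^{-1},\theta^{-1}a_1,\dots,\theta^{-1}a_j]).\]
This map is injective on cells and involves finitely many basis elements of $F$, so it defines a map over $\RR$. All faces of a regular cell are coned off to the same point. Hence $e=1-[d,\gamma]$ kills the regular cells of positive dimension and sends a regular $0$-cell $v$ to $c(v)$.

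Consequently $ze_k$ is determined by the coefficients of $z$ on the irregular cells, together with the sums of its coefficients over the regular $0$-cells in each fibre of $c$. These are at most $C\delta|V_k|$ integers whose absolute values sum to at most $\|z\|_1$. By \eqref{eq:count}, $\ent_R(e)\le\beta(C\delta,R)$, which tends to zero with $\delta$.
\end{proof}

\subsection{Counting cycles}
For $X\subseteq\R^m$ put $\vartheta_R(X)=\sum_{x\in X}e^{-\pi|x|^2/R^2}$, where $|x|$ is the Euclidean norm. We need two standard estimates, compare \cite{Ba}. For a subgroup $Z\le\Z^m$ and $y\in\R^m$,
\begin{equation}\label{eq:coset}
e^{-\pi|y|^2/R^2}\vartheta_R(Z)\le\vartheta_R(y+Z)\le\vartheta_R(Z).
\end{equation}
The first inequality follows by pairing $y+z$ with $y-z$, and the second by Poisson summation in the span of $Z$. Poisson summation also gives, for a positive definite matrix $Q\le r^{-2}$,
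\begin{equation}\label{eq:poisson}
1\le(\det Q)^{1/2}\sum_{y\in\Z^m}e^{-\pi yQy^T}\le\Big(\sum_{i\in\Z}e^{-\pi r^2i^2}\Big)^m.
\end{equation}

\begin{prop}\label{prop:count}
A finite thin complex $C$ is $L^2$-acyclic and satisfies $\tor(C)=0$.
\end{prop}
\begin{proof}
Let $n_j$ be the rank of $C_j$, and put $r_j=\rk d_j$ and $z_j=n_j-r_j$. Choose representatives $d_{j,k}$ of the differentials. Working upwards in $j$, replace by zero the $o(|V_k|)$ rows of $d_{j,k}$ which are not cycles. We then have a chain complex of free abelian groups for each $k$. Let $Z_{j,k}$ be its group of $j$-cycles. For $S\ge R\ge1$ define
\begin{align*}
f_j(R)&=\lim_\omega\frac1{|V_k|}\log\vartheta_R(Z_{j,k}),\\
\Theta_j(R,S)&=\lim_\omega\frac1{|V_k|}\log\sum_{y\in\Z^{n_j|V_k|}}\exp\big(-\pi|yd_{j,k}|^2/R^2-\pi|y|^2/S^2\big).
\end{align*}
Both are finite, since $\vartheta_R(\Z)\le1+R$. We compute $\Theta_j$ in two ways.

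\smallskip
\emph{Step 1:} There is $\epsilon(R)\to0$ such that, for fixed $R$ and $S\to\infty$, all limit points of $\Theta_j(R,S)-z_j\log S$ lie within $\epsilon(R)$ of $r_j\log R-\log\det'd_j$.

Apply \eqref{eq:poisson} to $Q=R^{-2}d_{j,k}d_{j,k}^T+S^{-2}$, which is at most $(\|d\|^2+1)R^{-2}$. The normalized spectral measures of $d_{j,k}d_{j,k}^T$ have uniformly bounded support, and their moments converge to those of the spectral measure $\mu_j$ of $d_jd_j^*$. So, up to an error $\epsilon(R)\to0$ independent of $S$, the number $\Theta_j(R,S)$ equals
\[-\frac12\int\log\Big(\frac\lambda{R^2}+\frac1{S^2}\Big)d\mu_j=z_j\log S+r_j\log R-\frac12\int_{(0,\infty)}\log\Big(\lambda+\frac{R^2}{S^2}\Big)d\mu_j.\]
Now use monotone convergence.

\smallskip
\emph{Step 2:} For fixed $R$ we have $\lim_{S\to\infty}\big(\Theta_j(R,S)-f_j(S)\big)=f_{j-1}(R)$.

Group the terms by $b=yd_{j,k}$ and pick a preimage $y_b$ of each boundary $b$. The sum defining $\Theta_j$ becomes
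\begin{equation}\label{eq:fibres}
\sum_be^{-\pi|b|^2/R^2}\,\vartheta_S(y_b+Z_{j,k}).
\end{equation}
By \eqref{eq:coset} it is at most $\vartheta_R(Z_{j-1,k})\vartheta_S(Z_{j,k})$. So $\Theta_j(R,S)\le f_{j-1}(R)+f_j(S)$.

For the lower bound, let $B_k$ be the ball $|b|^2\le M|V_k|$ in $\Z^{n_{j-1}|V_k|}$. The $\vartheta_R$-mass of its complement is at most
\[e^{-\pi M|V_k|/(2R^2)}(1+\sqrt2R)^{n_{j-1}|V_k|}.\]
This is at most $\frac12$ for a suitable $M=M(R)$. Every subgroup has mass at least $1$, so at least half of its mass lies in $B_k$. On $B_k$ we have $\|b\|_1\le R'|V_k|$ with $R'=\sqrt{n_{j-1}M}$.

Given $\eps>0$, choose $\gamma$ such that $e=1-[d,\gamma]$ has $\ent_{R'}(e)\le\eps$. Let $e_k=1-[d_k,\gamma_k]$, and let $Z'_k$ be the kernel of $e_k$ on $Z_{j-1,k}$. Along $\omega$, at most $e^{(\eps+o(1))|V_k|}$ cosets of $Z'_k$ in $Z_{j-1,k}$ meet $B_k$. By \eqref{eq:coset},
\[\vartheta_R(Z_{j-1,k})\le2e^{(\eps+o(1))|V_k|}\vartheta_R(Z'_k)\le4e^{(\eps+o(1))|V_k|}\vartheta_R(Z'_k\cap B_k).\]
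Each $b\in Z'_k\cap B_k$ is the boundary of $y_b=b\gamma_k$, and $|y_b|^2\le\|\gamma\|^2M|V_k|$. Keep only these terms in \eqref{eq:fibres} and use the lower bound in \eqref{eq:coset}. This gives
\[\Theta_j(R,S)\ge f_{j-1}(R)+f_j(S)-\eps-\pi\|\gamma\|^2M/S^2.\]
Let $S\to\infty$ and then $\eps\to0$.

\smallskip
\emph{Step 3:} Conclusion.

By Steps 1 and 2, all limit points of $z_j\log S-f_j(S)$ lie within $\epsilon(R)$ of the finite number
\[f_{j-1}(R)-r_j\log R+\log\det{}'d_j.\]
As $R$ is arbitrary, the limit $v_j=\lim_S(z_j\log S-f_j(S))$ exists and is finite, and
\[\lim_{R\to\infty}\big(r_j\log R-f_{j-1}(R)\big)=\log\det{}'d_j-v_j.\]
Comparison with the definition of $v_{j-1}$ yields
\[r_j=z_{j-1},\qquad\log\det{}'d_j=v_j+v_{j-1}\qquad\text{for all }j\in\Z.\]
The first equation says that $C$ is $L^2$-acyclic. Since $v_j=0$ whenever $C_j=0$, the second shows that the alternating sum of the $\log\det'd_j$ telescopes to zero.
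\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Let $Y$ be the acyclic $G$-CW-complex and $P$ a free $\Z G$-resolution of $\Z$. With the diagonal action, $C_*(Y)\otimes_\Z P$ is again a free resolution of $\Z$. Filter it by the skeleta of $Y$. The successive quotients are direct sums of shifts of the complexes $\Z G\otimes_{\Z G_\sigma}P$, where $G_\sigma$ is an isotropy group. These are thin by Lemma~\ref{lem:amenable}. By Lemma~\ref{lem:closure}, $C_*(Y)\otimes_\Z P$ is thin, and so is the homotopy equivalent finite complex $C_*(EG)$. Now apply Proposition~\ref{prop:count}.
\end{proof}

\begin{remark}
If the action is cocompact and the isotropy groups are of type $F$, Theorem~\ref{thm:torsion} also follows from \cite{LT} and additivity of the $L^2$-torsion; compare \cite{OS}. The point here is that neither finiteness assumption is needed. The proof also iterates. The isotropy groups may be taken from the smallest class which contains the infinite amenable groups and every group acting on an acyclic complex with isotropy groups in the class.
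\end{remark}

\begin{remark}[What remains open]\label{rem:open}
Theorem~\ref{thm:vanishing} needs no conjecture about $G$. In Theorem~\ref{thm:torsion} one would like to assume only the Determinant Conjecture for $G$, as Wegner does. Our counting argument needs finite models and does not give this. Some hypothesis of this kind is currently needed even to know that $\tor(G)$ is well defined, and a counterexample to the unrestricted Determinant Conjecture has been announced \cite{OAI}. We also do not know whether a group of type $F$ can contain an amenable subgroup which is not elementary amenable; our proofs do not depend on the answer.
\end{remark}

\end{document}
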